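\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\title{On the Weyl law for the Krasnosel'skii genus eigenvalues\\ of the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the eigenvalues $\lambda_k$ of the Dirichlet $p$-Laplacian defined by the Krasnosel'skii genus. We prove that $\lambda_k \sim C(N,p)\,(k/|\Omega|)^{p/N}$ in every open set $\Omega\subset\R^N$ of finite measure, which confirms a conjecture of Friedlander (1989) in its original form. The law remains valid for any subadditive index, for indefinite weights, and for the fractional $p$-Laplacian. Moreover, we estimate the remainder, and deduce that in a bounded Lipschitz domain a $k$-th eigenfunction has at most $k+O(k^{1-1/N}\log^2 k)$ nodal domains.
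\end{abstract}

\section{Introduction and preliminaries}\label{sec:intro}

Let us consider the eigenvalue problem
\begin{equation}\label{eq:D}
\tag{$D$}
\left\{
\begin{aligned}
-\Delta_p u &= \lambda |u|^{p-2}u &&\text{in } \Omega,\\
u&=0 &&\text{on } \partial\Omega,
\end{aligned}
\right.
\end{equation}
where $\Delta_p u=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$, $p>1$, and $\Omega\subset\R^N$, $N\ge1$, is a nonempty open set of finite measure. The Krasnosel'skii genus $\gamma(A)$ of a symmetric set $A\not\ni0$ is the least $k$ for which there is an odd continuous map $A\to S^{k-1}$. The classical Ljusternik--Schnirelman eigenvalues of \eqref{eq:D} are
\begin{equation}\label{eq:lk}
\lambda_k(\Omega):=\inf_{\gamma(A)\ge k}\ \max_{u\in A}\int_\Omega|\nabla u|^p\,dx,\quad k\in\mathbb N,
\end{equation}
where $A$ runs over compact symmetric subsets of $\{u\in W_0^{1,p}(\Omega):\ \|u\|_p=1\}$. For $p=2$ they form the whole spectrum and obey the Weyl law. For $p\ne2$ other eigenvalues may exist \cite{BobNLS}. The behavior of minimax eigenvalues as $k\to+\infty$ has been studied in two directions:
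\begin{itemize}
\item[1.] \textit{Order of growth.} Garc\'ia Azorero and Peral \cite{GP} and Friedlander \cite{F} showed that, in a regular bounded domain, $\lambda_k(\Omega)/k^{p/N}$ stays between two positive constants. Friedlander conjectured that the Weyl law holds, that is, this ratio converges to $C(N,p)|\Omega|^{-p/N}$. For the fractional $p$-Laplacian, Iannizzotto and Squassina \cite{IS} obtained upper and lower bounds with different exponents. We do not know of a Weyl law for that operator when $p\ne2$.
\item[2.] \textit{Other minimax sequences.} Mazurowski \cite{Maz}, building on ideas of Gromov and of Liokumovich, Marques and Neves \cite{LMN}, proved the Weyl law with $\gamma$ replaced by the Fadell--Rabinowitz cohomological index \cite{FR}. Bobkov \cite{BobPl} did the same for the cogenus, which gives the sequence of Dr\'abek and Robinson \cite{DR}.
\end{itemize}
Both proofs in the second direction use that the counting function of the eigenvalues is \emph{superadditive} over disjoint subdomains. This property is not known for the genus. For this reason, Friedlander's conjecture for the sequence \eqref{eq:lk} is recorded as an open problem in \cite[Section~3]{BobPl}.

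Our purpose is to prove the conjecture. The first ingredient resembles the linking argument by which Bobkov and Tanaka \cite[Lemmas~3.1 and 3.2]{BT} solve resonant $(p,q)$-Laplace equations. There, a sufficiently large odd family is forced to meet the cone
$$
Y(\lambda)=\{u:\ \|\nabla u\|_p^p\ge\lambda\|u\|_p^p\},
$$
and on this cone the terms of lower order are absorbed by the leading one. We impose cone conditions of this kind on many small cubes at once. They cost a controlled amount of genus, and they allow us to absorb the error made by cutting a function off. The second ingredient is a packing inequality (Proposition~\ref{prop:pack}). It is derived from subadditivity alone and takes the place of superadditivity.

Several steps have older roots. The subadditivity of the genus over cubes is used in \cite{F}, and Dirichlet and Neumann counting functions are compared in \cite{Maz}. The packing is modelled on P\'olya's tiling argument \cite{Polya}. Sparsely occupied cubes are treated in the spirit of Rozenblum \cite{Roz}, and the dyadic decomposition of Section~\ref{sec:rem} goes back to Courant \cite{Cou}.

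\smallskip
We now describe the general setting. By an \textit{index} we mean a function $i$ with values in $\mathbb N\cup\{0\}$, defined on compact symmetric subsets of real Banach spaces which do not contain $0$, such that $i(\emptyset)=0$ and
\begin{enumerate}[label={\rm(I\arabic*)}]
\item\label{I1} $i(A)\le i(B)$ if there is an odd continuous map $A\to B$;
\item\label{I2} $i(A\cup B)\le i(A)+i(B)$;
\item\label{I3} $i(S^{k-1})=k$ for all $k\in\mathbb N$.
\end{enumerate}
The genus and the cohomological index are indices, and the latter does not exceed the former, see \cite{PAO,Rab}. For an open symmetric set $M\not\ni0$, we let $i(M)$ be the supremum of $i(A)$ over all compact symmetric $A\subset M$.

Fix $s\in(0,1]$ and put $d:=N/(sp)$. For an open set $U\subset\R^N$, let $\|u\|_U^p:=\int_U|u|^p\,dx$ and
$$
E_U(u):=\int_U|\nabla u|^p\,dx\quad\text{if } s=1,\qquad
E_U(u):=\int_U\int_U\frac{|u(x)-u(y)|^p}{|x-y|^{N+sp}}\,dx\,dy\quad\text{if } s<1.
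$$
We write $E:=E_{\R^N}$ and denote by $X_0(\Omega)$ the closure of $C_0^\infty(\Omega)$ in $W^{s,p}(\R^N)$. Note that $E_{hU}(u(\cdot/h))=h^{N-sp}E_U(u)$ for $h>0$, and
\begin{equation}\label{eq:sum}
\sum_j E_{U_j}(u)\le E_U(u)\quad\text{for pairwise disjoint open sets } U_j\subset U.
\end{equation}
If $U$ is a bounded Lipschitz domain, then there is a bounded linear extension operator $W^{s,p}(U)\to W^{s,p}(\R^N)$, and there are $r>p$ and $C_U>0$ such that
\begin{gather}
\label{eq:poinc}
\|u\|_U^p\le C_U E_U(u)\quad\text{if } \int_U u\,dx=0,\\
\label{eq:sob}
\|u\|_{L^r(U)}^p\le C_U\left(E_U(u)+\|u\|_U^p\right)\quad\text{for all } u\in W^{s,p}(U).
\end{gather}
For $s<1$, see \cite{DPV}; in this case \eqref{eq:poinc} follows from Jensen's inequality.

Given $m\in L^\infty(\Omega)$ and $\lambda>0$, we set $m_+:=\max\{m,0\}$,
$$
M_0(\lambda;\Omega,m):=\Big\{u\in X_0(\Omega):\ E(u)<\lambda\int_\Omega m|u|^p\,dx\Big\},\qquad
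\cN(\lambda;\Omega,m):=i\big(M_0(\lambda;\Omega,m)\big).
$$
Define minimax values as in \eqref{eq:lk}, with the index $i$, the energy $E$, and the constraint $\int_\Omega m|u|^p\,dx=1$. Projecting radially onto the constraint and using \ref{I1}, we see that $\cN(\lambda;\Omega,m)$ is the number of these values which are less than $\lambda$.

\section{Main results}\label{sec:main}

The results fall into two groups. The first concerns the leading term of the asymptotics, and the second concerns the remainder.

\subsection{Weyl law}

\begin{theorem}\label{thm:fried}
Let $p>1$ and $N\ge1$. There exists $C(N,p)\in(0,+\infty)$ such that, for every nonempty open set $\Omega\subset\R^N$ of finite measure, the genus eigenvalues \eqref{eq:lk} satisfy
$$
\lim_{k\to+\infty}\frac{\lambda_k(\Omega)}{k^{p/N}}=\frac{C(N,p)}{|\Omega|^{p/N}}.
$$
\end{theorem}

To identify the constant, we introduce, for an open set $U$ and $\mu>0$, the complementary cones
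$$
M(U,\mu):=\{u\in W^{s,p}(U):\ E_U(u)<\mu\|u\|_U^p\},\qquad
Y(U,\mu):=W^{s,p}(U)\setminus M(U,\mu).
$$
Let $K:=(0,1)^N$, and define
\begin{equation}\label{eq:c}
n(t):=i\big(M(K,t^{sp})\big),\qquad c=c(i,N,p,s):=\inf_{t>0}\frac{n(t)}{t^N}.
\end{equation}

\begin{theorem}\label{thm:weyl}
Let $i$ be an index, $p>1$, and $s\in(0,1]$. Then $c\in(0,+\infty)$, and for every open set $\Omega\subset\R^N$ of finite measure and every $m\in L^\infty(\Omega)$,
$$
\lim_{\lambda\to+\infty}\lambda^{-d}\,\cN(\lambda;\Omega,m)=c\int_\Omega m_+^d\,dx.
$$
\end{theorem}

Theorem~\ref{thm:fried} is the case $i=\gamma$, $s=1$, $m=1$, with $C(N,p)=c^{-p/N}$. The case $s<1$ is the Weyl law for the fractional $p$-Laplacian. The same constant governs the problems without boundary conditions.

\begin{theorem}\label{thm:neu}
Let $i$ be an index and $p>1$. Then the following assertions hold:
\begin{enumerate}[label={\rm(\roman*)}]
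\item\label{neu:1} if $s\in(0,1]$ and $\Omega$ is a bounded Lipschitz domain, then $\lambda^{-d}\,i(M(\Omega,\lambda))\to c|\Omega|$ as $\lambda\to+\infty$;
\item\label{neu:2} if $s=1$ and $\mathcal M$ is a closed smooth Riemannian manifold of dimension $N$, then, with $M(\mathcal M,\lambda)\subset W^{1,p}(\mathcal M)$ defined in the same way, $\lambda^{-N/p}\,i(M(\mathcal M,\lambda))\to c\operatorname{vol}(\mathcal M)$ as $\lambda\to+\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:def}
Two common changes in the definitions do not affect these statements. First, one can apply the genus to the open cones themselves rather than to their compact subsets, see Remark~\ref{rem:open}. Second, one can replace $X_0(\Omega)$ by the larger space of all $u\in W^{s,p}(\R^N)$ vanishing a.e.\ outside $\Omega$, since the proof of the upper bound uses only this property.
\end{remark}

\subsection{Remainder and nodal domains}

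In this subsection, $s=1$, $\Omega$ is a bounded Lipschitz domain, and $\cN(\lambda):=\cN(\lambda;\Omega,1)$.

\begin{theorem}\label{thm:rem}
Let $p>1$. There exists $C>0$ such that the following assertions hold for all sufficiently large $\lambda$:
\begin{enumerate}[label={\rm(\roman*)}]
\item\label{rem:1} for any given index, in particular for the genus,
$$
\cN(\lambda)\ge c|\Omega|\lambda^{N/p}-C\lambda^{(N-1)/p}\log^2\lambda;
$$
\item\label{rem:2} for the cohomological index,
$$
\big|\cN(\lambda)-c|\Omega|\lambda^{N/p}\big|\le C\lambda^{(N-1)/p}\log^2\lambda.
$$
\end{enumerate}
\end{theorem}

Denote by $\nu(\varphi)$ the number of nodal domains of an eigenfunction $\varphi$ of \eqref{eq:D}. Courant's bound $\nu(\varphi_k)\le k$ is not known for $p\ne2$ in general. Dr\'abek and Robinson \cite{DR2} proved that $\nu(\varphi_k)\le2k-2$ for $k\ge2$. The upper bounds on $\limsup\nu(\varphi_k)/k$ which are obtained in \cite{BobPl} for all $p$ are $2\sqrt3/\pi$, $3\sqrt2/\pi$, $16/\pi^2$ for $N=2,3,4$, and $2$ for $N\ge5$. Bounds below $1$ are found there for $p$ near $2$, and for $p$ near $1$ if $N=2,3$. We recover Courant's bound up to a term of lower order for all $p$ and $N$.

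\begin{proposition}\label{prop:nodal}
Let $p>1$. There exists $C>0$ such that, for every $k\ge2$ and every eigenfunction $\varphi_k$ associated with the $k$-th genus or cohomological index eigenvalue,
$$
\nu(\varphi_k)\le k+Ck^{1-1/N}\log^2k.
$$
\end{proposition}

\begin{remark}
We do not compute $c$ for $p\ne2$, and we do not claim that it is the same for all indices. For the genus, our estimate of the remainder is one-sided. The strict inequality $\limsup\nu(\varphi_k)/k<1$ for general $p$ is not proved here either.
\end{remark}

\medskip
Section~\ref{sec:link} contains the linking and packing inequalities. Theorems~\ref{thm:weyl} and \ref{thm:neu} are proved in Section~\ref{sec:weyl}, and Theorem~\ref{thm:rem} and Proposition~\ref{prop:nodal} in Section~\ref{sec:rem}.

\section{Proofs. Linking and packing}\label{sec:link}

All cubes below are open and have edges parallel to the axes, and $\ell(Q)$ is the side length of a cube $Q$. By scaling,
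\begin{equation}\label{eq:scal}
i\big(M(Q,\mu)\big)=n\big(\ell(Q)\,\mu^{1/(sp)}\big).
\end{equation}
Note also that $i(V\setminus\{0\})=\dim V$ for any finite-dimensional space $V$, by \ref{I1} and \ref{I3}.

\begin{lemma}\label{lem:cover}
Let $X,X_1,\dots,X_J$ be Banach spaces, let $M\subset X\setminus\{0\}$ and $M_j\subset X_j\setminus\{0\}$ be open symmetric sets, and let $T_j:X\to X_j$ be bounded linear operators. Assume that for each $u\in M$ there is $j$ such that $T_ju\in M_j$. Then $i(M)\le\sum_j i(M_j)$.
\end{lemma}
\begin{proof}
The functions $\delta_j(u):=\operatorname{dist}(T_ju,X_j\setminus M_j)$ are even and continuous, and $\max_j\delta_j>0$ on $M$. Let $A\subset M$ be compact and symmetric. Then $\max_j\delta_j\ge\delta$ on $A$ for some $\delta>0$. Hence $A$ is the union of the compact symmetric sets $A_j:=\{u\in A:\ \delta_j(u)\ge\delta\}$, and $T_jA_j\subset M_j$. By \ref{I2} and \ref{I1}, we get $i(A)\le\sum_ji(A_j)\le\sum_ji(M_j)$.
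\end{proof}

\begin{remark}\label{rem:open}
If $f_j:M_j\to S^{k_j-1}$ are odd and continuous, then $u\mapsto(\delta_j(u)f_j(T_ju))_{j=1}^J$ is an odd continuous map of $M$ into $\R^{k_1+\dots+k_J}\setminus\{0\}$. Here the $j$-th component is set to zero where $\delta_j=0$. Thus Lemma~\ref{lem:cover} also holds for the genus of the open sets themselves. In Sections~\ref{sec:link} and \ref{sec:weyl} we use nothing about $i$ except this lemma and the value of $i(V\setminus\{0\})$.
\end{remark}

The next statement is the localized linking principle. It follows by applying Lemma~\ref{lem:cover} to $T$ and to the restriction operators, and then using \eqref{eq:scal}.

\begin{lemma}\label{lem:link}
Let $M\subset X\setminus\{0\}$ and $M'\subset X'\setminus\{0\}$ be open symmetric subsets of Banach spaces, and let $T:X\to X'$ be a bounded linear operator. Let $R_1,\dots,R_J$ be cubes such that each restriction $u\mapsto u|_{R_j}$ is a bounded operator from $X$ to $W^{s,p}(R_j)$, and let $\mu_j>0$. Assume that $Tu\in M'$ for every $u\in M$ which satisfies $u|_{R_j}\in Y(R_j,\mu_j)$ for all $j$. Then
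$$
i(M)\le i(M')+\sum_{j=1}^J n\big(\ell(R_j)\,\mu_j^{1/(sp)}\big).
$$
\end{lemma}

\begin{lemma}\label{lem:n}
The function $n$ is finite and nondecreasing, $c\in(0,+\infty)$, and $n(t)/t^N\to c$ as $t\to+\infty$.
\end{lemma}
\begin{proof}
The monotonicity is clear. Let $l\in\mathbb N$, and divide $K$ into $l^N$ equal cubes. If $u\in M(K,(lt)^{sp})$, then \eqref{eq:sum} gives $u|_Q\in M(Q,(lt)^{sp})$ for one of these cubes $Q$. By Lemma~\ref{lem:cover} and \eqref{eq:scal},
\begin{equation}\label{eq:nsub}
n(lt)\le l^Nn(t).
\end{equation}
If $C_Kt^{sp}\le1$, then \eqref{eq:poinc} shows that $u\mapsto\int_Ku\,dx$ maps $M(K,t^{sp})$ into $\R\setminus\{0\}$, so that $n(t)\le1$. Together with \eqref{eq:nsub}, this proves that $n$ is finite. For any $t,\tau>0$ we have $n(\tau)\le\lceil\tau/t\rceil^Nn(t)$, whence
$$
\limsup_{\tau\to+\infty}\frac{n(\tau)}{\tau^N}\le\frac{n(t)}{t^N}.
$$
Therefore $n(\tau)/\tau^N$ converges to the infimum $c$.

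It remains to check that $c>0$. Fix a nonzero function in $C_0^\infty(K)$, place a rescaled copy of it in each of the $l^N$ cubes, and let $V$ be the span of these copies. Then $\dim V=l^N$ and $\|\nabla u\|_p=Cl\|u\|_p$ for $u\in V$, with $C$ independent of $l$. If $s<1$, we split the integral at $|z|=1/l$ and obtain
$$
E(u)=\int_{\R^N}\frac{\|u(\cdot+z)-u\|_p^p}{|z|^{N+sp}}\,dz\le C\left(l^{sp-p}\|\nabla u\|_p^p+l^{sp}\|u\|_p^p\right).
$$
In both cases $V\setminus\{0\}\subset M(K,(C_1l)^{sp})$ for some $C_1$ independent of $l$. Thus $n(C_1l)\ge l^N$ and $c\ge C_1^{-N}$.
\end{proof}

For cubes $Q_1,\dots,Q_J$ and numbers $\mu_1,\dots,\mu_J>0$, consider the cone
\begin{equation}\label{eq:J}
\cJ:=\Big\{(u_j)\in\prod_{j=1}^JW^{s,p}(Q_j):\ \sum_{j=1}^J\big(E_{Q_j}(u_j)-\mu_j\|u_j\|_{Q_j}^p\big)<0\Big\}.
\end{equation}
For a general index we cannot bound $i(\cJ)$ from below by $\sum_ji(M(Q_j,\mu_j))$. However, it is bounded from below by the sum of the corresponding Weyl terms, with no error.

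\begin{proposition}\label{prop:pack}
Let $t_j:=\ell(Q_j)\,\mu_j^{1/(sp)}$. Then $i(\cJ)\ge c\sum_{j=1}^Jt_j^N$.
\end{proposition}
\begin{proof}
The set $\cJ$ becomes smaller when the numbers $\mu_j$ decrease. Hence it suffices to treat rational $t_j$, say $t_j=k_j\tau$ with $k_j\in\mathbb N$ and $\tau>0$. Dilating each $u_j$ and multiplying it by a suitable positive constant, we may also assume that $\mu_j=1$ and $\ell(Q_j)=t_j$.

Put $S:=\sum_jk_j^N$, and let $l$ be a common multiple of $k_1,\dots,k_J$. Take a cube $P$ of side $Sl\tau$ and divide it into $S^N$ equal blocks of side $l\tau$. For each $j$, allot $S^{N-1}k_j^N$ blocks to $Q_j$. This uses up all the blocks. Divide each block allotted to $Q_j$ into $(l/k_j)^N$ translates of $Q_j$. In this way $P$ is tiled by exactly
$$
L:=S^{N-1}l^N
$$
translates of each $Q_j$. We sort the tiles into $L$ groups, each of which contains one translate of $Q_j$ for every $j$.

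Let $u\in M(P,1)$. By \eqref{eq:sum}, the sum of $E_Q(u)-\|u\|_Q^p$ over all tiles $Q$ is negative. Hence the sum over one of the groups is negative, that is, the translated restrictions of $u$ to the tiles of this group form an element of $\cJ$. Now \eqref{eq:c}, \eqref{eq:scal} and Lemma~\ref{lem:cover} give
$$
c\,(Sl\tau)^N\le n(Sl\tau)\le L\,i(\cJ).
$$
Consequently, $i(\cJ)\ge cS\tau^N=c\sum_jt_j^N$.
\end{proof}

\section{Proofs. Weyl law}\label{sec:weyl}

We establish the upper and the lower bound of Theorem~\ref{thm:weyl} separately, and then derive Theorem~\ref{thm:neu}.

\subsection{Upper bound}

\begin{proposition}\label{prop:up}
Let $|\Omega|<+\infty$ and $m\in L^\infty(\Omega)$. Then $\cN(\lambda;\Omega,m)$ is finite, and
$$
\limsup_{\lambda\to+\infty}\lambda^{-d}\cN(\lambda;\Omega,m)\le c\int_\Omega m_+^d\,dx.
$$
\end{proposition}
\begin{proof}
The function $m_+$ is a uniform limit of positive simple functions which lie above it, and $\cN$ is nondecreasing in $m$. So we may assume that $m=\sum_{l=1}^Lv_l1_{F_l}$, where $v_l>0$ and the measurable sets $F_l$ form a partition of $\Omega$. Put $v:=\max\{1,v_1,\dots,v_L\}$.

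Fix $\tau>0$ and $\eps\in(0,1/2)$, and tile $\R^N$ by the standard grid of cubes of side $h:=\tau\lambda^{-1/(sp)}$. For such a cube $Q$ and a measurable set $F\subset Q$, H\"older's inequality and \eqref{eq:sob} yield, after scaling,
$$
\int_F|u|^p\,dx\le C_K\Big(\frac{|F|}{|Q|}\Big)^{1-p/r}\left(h^{sp}E_Q(u)+\|u\|_Q^p\right).
$$
Since $\lambda h^{sp}=\tau^{sp}$, there is $\delta>0$ independent of $\lambda$ such that
\begin{equation}\label{eq:small}
v\lambda\int_F|u|^p\,dx\le\eps\left(E_Q(u)+\lambda\|u\|_Q^p\right)\quad\text{whenever } |F|\le L\delta|Q|.
\end{equation}
Let us say that $l$ is \emph{present} in $Q$ if $|F_l\cap Q|\ge\delta|Q|$. Let $F_Q$ be the union of the sets $F_l\cap Q$ over those $l$ which are not present in $Q$. Then \eqref{eq:small} applies to $F=F_Q$.

Take $u\in M_0(\lambda;\Omega,m)$. By \eqref{eq:sum}, some cube $Q$ of the grid satisfies
\begin{equation}\label{eq:badQ}
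E_Q(u)<\lambda\int_{Q\cap\Omega}m|u|^p\,dx.
\end{equation}
Suppose that no $l$ is present in $Q$. Then $u=0$ a.e.\ in $Q\setminus F_Q$, and \eqref{eq:small} gives $(1-\eps)v\lambda\|u\|_Q^p\le\eps E_Q(u)$, contrary to \eqref{eq:badQ}. Thus we can choose, among the indices present in $Q$, an index $l$ with the largest $v_l$. Then $m\le v_l+v1_{F_Q}$ in $Q\cap\Omega$, and \eqref{eq:small} and \eqref{eq:badQ} imply
$$
u|_Q\in M(Q,\lambda w_l),\quad\text{where } w_l:=\frac{v_l+\eps}{1-\eps}.
$$
Let $G_l$ be the union of the cubes in which $l$ is present. There are finitely many of them, since $|F_l|<+\infty$. By Lemma~\ref{lem:cover} and \eqref{eq:scal},
\begin{equation}\label{eq:up1}
\cN(\lambda;\Omega,m)\le\sum_{l=1}^L\frac{|G_l|}{h^N}\,n\big(\tau w_l^{1/(sp)}\big)
=\lambda^d\sum_{l=1}^L|G_l|\,\frac{n\big(\tau w_l^{1/(sp)}\big)}{\tau^N}.
\end{equation}
Let $P_h$ be the operator of averaging over the cubes of the grid, so that $P_hg\to g$ in $L^1(\R^N)$ as $h\to0$ for any $g\in L^1(\R^N)$. As $P_h1_{F_l}\ge\delta$ in $G_l$, we have
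$$
|G_l|\le|F_l|+|G_l\setminus F_l|\le|F_l|+\delta^{-1}\|P_h1_{F_l}-1_{F_l}\|_{L^1(\R^N)}\to|F_l|
\quad\text{as } \lambda\to+\infty.
$$
We divide \eqref{eq:up1} by $\lambda^d$ and let successively $\lambda\to+\infty$, $\tau\to+\infty$, and $\eps\to0$. By Lemma~\ref{lem:n}, the resulting bound is $c\sum_l|F_l|v_l^d=c\int_\Omega m^d\,dx$.
\end{proof}

\subsection{Lower bound}

We pass from the cone \eqref{eq:J} to the Dirichlet problem by a cut-off. Its cost in energy is described by the following lemma.

\begin{lemma}\label{lem:cut}
Let $Q_1,\dots,Q_J$ be disjoint cubes with union $\Omega_0$, let $\phi_j\in C_0^\infty(Q_j)$ satisfy $0\le\phi_j\le1$, and let $\eps>0$. Then $T(u_j):=\sum_j\phi_ju_j$ defines a bounded operator $\prod_jW^{s,p}(Q_j)\to X_0(\Omega_0)$, and there is $C>0$ such that
$$
E\big(T(u_j)\big)\le(1+\eps)\sum_jE_{Q_j}(u_j)+C\sum_j\|u_j\|_{Q_j}^p.
$$
\end{lemma}
\begin{proof}
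We use the inequality $(a+b)^p\le(1+\eps)a^p+C_\eps b^p$ for $a,b\ge0$. If $s=1$, it suffices to note that $|\nabla(\phi_ju_j)|\le|\nabla u_j|+|\nabla\phi_j||u_j|$.

Let $s<1$ and $w:=T(u_j)$. For $x,y\in Q_j$ we have
$$
|w(x)-w(y)|\le|u_j(x)-u_j(y)|+|\phi_j(x)-\phi_j(y)||u_j(y)|.
$$
Moreover, $\int_{\R^N}|\phi_j(x)-\phi_j(y)|^p|x-y|^{-N-sp}\,dx$ is bounded in $y$, since $\phi_j$ is bounded and Lipschitz. This estimates the integrals over $Q_j\times Q_j$. Put $\delta:=\min_j\operatorname{dist}(\operatorname{supp}\phi_j,\partial Q_j)>0$. If $x$ and $y$ do not belong to the same cube and $w(x)\ne w(y)$, then $|x-y|\ge\delta$. Hence such pairs contribute at most $2^p\|w\|_p^p\int_{|z|\ge\delta}|z|^{-N-sp}\,dz$.

In both cases $w\in W^{s,p}(\R^N)$ has compact support in $\Omega_0$, and mollification shows that $w\in X_0(\Omega_0)$.
\end{proof}

\begin{proposition}\label{prop:low}
Let $Q_1,\dots,Q_J$ be disjoint cubes with union $\Omega_0$, and let $m_0=\sum_jm_j1_{Q_j}$ with constants $m_j>0$. Then
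$$
\liminf_{\lambda\to+\infty}\lambda^{-d}\cN(\lambda;\Omega_0,m_0)\ge c\int_{\Omega_0}m_0^d\,dx.
$$
\end{proposition}
\begin{proof}
Put $I:=\int_{\Omega_0}m_0^d\,dx$, and let $\cJ$ be the cone \eqref{eq:J} with $\mu_j=\lambda m_j$. By Proposition~\ref{prop:pack}, $i(\cJ)\ge cI\lambda^d$.

Fix $\eps\in(0,1)$ and an integer $l\ge3$. Divide each $Q_j$ into $l^N$ equal cubes, and let $\mathcal R_j$ be the family of those which touch $\partial Q_j$. It has at most $2Nl^{N-1}$ elements. Choose $\phi_j\in C_0^\infty(Q_j)$ such that $0\le\phi_j\le1$ and $\phi_j=1$ on all the other cubes of the division. Let $T$ be the operator from Lemma~\ref{lem:cut}.

Assume that $u=(u_j)\in\cJ$ satisfies
\begin{equation}\label{eq:cones}
u_j|_R\in Y(R,\lambda m_j/\eps)\quad\text{for all } R\in\mathcal R_j \text{ and all } j.
\end{equation}
Denote $a:=\sum_jE_{Q_j}(u_j)$ and $b:=\sum_jm_j\|u_j\|_{Q_j}^p$, so that $a<\lambda b$. By \eqref{eq:cones} and \eqref{eq:sum}, only a small part of $b$ is affected by the cut-off:
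$$
\sum_j\sum_{R\in\mathcal R_j}m_j\|u_j\|_R^p\le\frac{\eps}{\lambda}\,a<\eps b.
$$
Hence $\int_{\Omega_0}m_0|Tu|^p\,dx>(1-\eps)b$. On the other hand, Lemma~\ref{lem:cut} gives $E(Tu)\le((1+\eps)\lambda+C)b$, where $C$ does not depend on $\lambda$ and $u$. Therefore,
$$
Tu\in M_0(\lambda';\Omega_0,m_0),\quad\text{where } \lambda':=\frac{(1+\eps)\lambda+C}{1-\eps}.
$$
Applying Lemma~\ref{lem:link}, we arrive at
$$
\cN(\lambda';\Omega_0,m_0)\ge cI\lambda^d-2Nl^{N-1}\sum_jn\Big(\frac{\ell(Q_j)}{l}\Big(\frac{\lambda m_j}{\eps}\Big)^{1/(sp)}\Big).
$$
We let $\lambda\to+\infty$ and use Lemma~\ref{lem:n} to get
$$
\liminf_{\lambda'\to+\infty}(\lambda')^{-d}\cN(\lambda';\Omega_0,m_0)\ge\Big(\frac{1-\eps}{1+\eps}\Big)^dcI\Big(1-\frac{2N}{l\eps^d}\Big).
$$
It remains to let $l\to+\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
In view of Lemma~\ref{lem:n} and Proposition~\ref{prop:up}, only the lower bound is left. For $k\in\mathbb N$, consider the dyadic cubes $Q\subset\Omega$ of side $2^{-k}$ on which the mean value of $m$ is positive. There are finitely many of them. Let $\Omega_k$ be their union. Let $m_k$ be equal to the mean value of $m$ on each of these cubes, and to zero elsewhere. By the Lebesgue differentiation theorem, $m_k\to m_+$ and $1_{\Omega_k}(m_k-m)_+\to0$ a.e.\ in $\Omega$. All these functions are uniformly bounded, and so
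\begin{equation}\label{eq:mk}
\int_{\Omega_k}m_k^d\,dx\to\int_\Omega m_+^d\,dx\quad\text{and}\quad\int_{\Omega_k}(m_k-m)_+^d\,dx\to0.
\end{equation}
Let $\eps\in(0,1)$. Any $u\in M_0(\lambda;\Omega_k,m_k)$ satisfies at least one of the inequalities
$$
(1-\eps)E(u)<\lambda\int_\Omega m|u|^p\,dx,\qquad\eps E(u)<\lambda\int_{\Omega_k}(m_k-m)|u|^p\,dx.
$$
Thus, Lemma~\ref{lem:cover} yields
$$
\cN(\lambda;\Omega_k,m_k)\le\cN\Big(\frac{\lambda}{1-\eps};\Omega,m\Big)+\cN\Big(\frac\lambda\eps;\Omega_k,m_k-m\Big).
$$
We apply Proposition~\ref{prop:low} to the left-hand side and Proposition~\ref{prop:up} to the last term, and obtain
$$
(1-\eps)^{-d}\liminf_{\lambda\to+\infty}\lambda^{-d}\cN(\lambda;\Omega,m)\ge c\int_{\Omega_k}m_k^d\,dx-c\,\eps^{-d}\int_{\Omega_k}(m_k-m)_+^d\,dx.
$$
Letting $k\to+\infty$ with the help of \eqref{eq:mk}, and then $\eps\to0$, we complete the proof.
\end{proof}

\subsection{Neumann problem and closed manifolds}

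\begin{proof}[Proof of Theorem~\ref{thm:neu}]
\ref{neu:1} The restriction to $\Omega$ maps $M_0(\lambda;\Omega,1)$ into $M(\Omega,\lambda)$. Hence the lower bound follows from Theorem~\ref{thm:weyl}.

For the upper bound, take a ball $B\supset\overline\Omega$ and a bounded linear extension operator $P:W^{s,p}(\Omega)\to X_0(B)$. By \eqref{eq:poinc}, there is $C_1>0$ such that $E(Pu)\le C_1E_\Omega(u)$ whenever $\int_\Omega u\,dx=0$. Let $Q_1,\dots,Q_J\subset\Omega$ be disjoint cubes, $\Sigma:=\Omega\setminus\bigcup_jQ_j$, and $\eps\in(0,1)$.

Take $u\in M(\Omega,\lambda)$, and assume that $\int_\Omega u\,dx=0$ and $u|_{Q_j}\in Y(Q_j,\lambda/(1-\eps))$ for all $j$. Then
$$
E_\Omega(u)<\lambda\|u\|_\Omega^p\le(1-\eps)E_\Omega(u)+\lambda\int_\Sigma|u|^p\,dx,
$$
which implies $Pu\in M_0(C_1\lambda/\eps;B,1_\Sigma)$. By Lemma~\ref{lem:cover},
$$
i(M(\Omega,\lambda))\le1+\sum_ji\Big(M\Big(Q_j,\frac{\lambda}{1-\eps}\Big)\Big)+\cN\Big(\frac{C_1\lambda}{\eps};B,1_\Sigma\Big).
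$$
Using \eqref{eq:scal}, Lemma~\ref{lem:n} and Proposition~\ref{prop:up}, we get
$$
\limsup_{\lambda\to+\infty}\lambda^{-d}\,i(M(\Omega,\lambda))\le c(1-\eps)^{-d}|\Omega|+c(C_1/\eps)^d|\Sigma|.
$$
We let first $|\Sigma|\to0$ and then $\eps\to0$.

\ref{neu:2} Let $\eps>0$. Choose a smooth triangulation of $\mathcal M$ so fine that each closed simplex lies in a chart which distorts lengths by a factor of at most $1+\eps$. The images $V_1,\dots,V_J\subset\R^N$ of the open $N$-simplices are bounded Lipschitz domains. Translating them, we may assume that they are disjoint. Put $V:=\bigcup_jV_j$. The charts change volumes by a factor of at most $(1+\eps)^N$, and Rayleigh quotients by a factor of at most $\kappa:=(1+\eps)^{p+2N}$. Hence Lemma~\ref{lem:cover} gives
$$
\cN(\lambda/\kappa;V,1)\le i(M(\mathcal M,\lambda))\le\sum_ji(M(V_j,\kappa\lambda)).
$$
We apply Theorem~\ref{thm:weyl} to the open set $V$ and assertion \ref{neu:1} to each $V_j$, and let $\eps\to0$.
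\end{proof}

\section{Proofs. Remainder and nodal domains}\label{sec:rem}

Throughout this section $s=1$, and $C$ denotes positive constants independent of $\lambda$ and $t$. We need a cut-off which is more economical than that of Lemma~\ref{lem:cut}. Put $\Lambda:=(p+1)e^{\sqrt N}$.

\begin{lemma}\label{lem:exp}
Let $Q$ be a cube and $\lambda>0$, and assume that $t:=\ell(Q)\lambda^{1/p}\ge2$. Then there exist a bounded linear operator $T_Q:W^{1,p}(Q)\to W_0^{1,p}(Q)$ and a family $\mathcal R_Q$ of at most $C(N,p)\,t^{N-1}\log t$ cubes $R\subset Q$ with $\ell(R)\le\lambda^{-1/p}$ such that
$$
E_Q(T_Qu)-\lambda\|T_Qu\|_Q^p\le E_Q(u)-\lambda\Big(1-\frac1t\Big)\|u\|_Q^p
$$
whenever $u|_R\in Y(R,\Lambda\lambda)$ for all $R\in\mathcal R_Q$.
\end{lemma}
\begin{proof}
By scaling, we may assume that $\lambda=1$ and $\ell(Q)=t$. Define
$$
\rho(x):=\operatorname{dist}(x,\partial Q),\qquad\psi:=e^{-\rho},\qquad T_Qu:=(1-\psi)u.
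$$
Since $1-\psi$ is Lipschitz and vanishes on $\partial Q$, the operator $T_Q$ maps $W^{1,p}(Q)$ boundedly into $W_0^{1,p}(Q)$. As $|\nabla\psi|=\psi$ a.e., convexity gives
$$
|\nabla T_Qu|^p\le\big((1-\psi)|\nabla u|+\psi|u|\big)^p\le(1-\psi)|\nabla u|^p+\psi|u|^p,
\qquad|T_Qu|^p\ge(1-p\psi)|u|^p.
$$
Therefore,
\begin{equation}\label{eq:exp}
E_Q(T_Qu)-\|T_Qu\|_Q^p\le E_Q(u)-\|u\|_Q^p+\int_Q\psi\big((p+1)|u|^p-|\nabla u|^p\big)\,dx.
\end{equation}
Divide $Q$ into $\lceil t\rceil^N$ equal cubes. Their side lies in $[1/2,1]$. Let $\mathcal R_Q$ consist of those which contain a point where $\rho<\log((p+1)t)$. There are at most $C(N,p)\,t^{N-1}\log t$ of them.

On each cube $R$ of the division, $\sup_R\psi\le e^{\sqrt N}\inf_R\psi$. Hence, if $R\in\mathcal R_Q$ and $u|_R\in Y(R,\Lambda)$, then
$$
\int_R\psi|\nabla u|^p\,dx\ge\Lambda\inf_R\psi\,\|u\|_R^p\ge(p+1)\int_R\psi|u|^p\,dx.
$$
On the remaining cubes, $(p+1)\psi\le1/t$. Thus the last integral in \eqref{eq:exp} does not exceed $\|u\|_Q^p/t$.
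\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rem}]
Let $t:=\lambda^{1/p}$ be large, and choose $j_0\in\mathbb N$ such that $2\le2^{-j_0}t<4$. Let $\cQ$ be the family of maximal elements among the dyadic cubes which are contained in $\Omega$ and have side $2^{-j}$, $0\le j\le j_0$. These cubes are disjoint.

Since $\Omega$ is a bounded Lipschitz domain, at most $C2^{j(N-1)}$ dyadic cubes of side $2^{-j}$ meet $\partial\Omega$. The parent of any cube of $\cQ$ of side $2^{-j}$, $j\ge1$, meets $\partial\Omega$. Hence $\cQ$ contains at most $C2^{j(N-1)}$ cubes of side $2^{-j}$ for each $j$. Up to a null set, the rest of $\Omega$ is covered by at most $Ct^{N-1}$ dyadic cubes of side $2^{-j_0}$ which meet $\partial\Omega$. Setting $t_Q:=\ell(Q)t\in[2,t]$, we therefore have
\begin{equation}\label{eq:whit}
|\Omega|t^N-Ct^{N-1}\le\sum_{Q\in\cQ}t_Q^N\le|\Omega|t^N,\qquad\sum_{Q\in\cQ}t_Q^{N-1}\le Ct^{N-1}\log t.
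\end{equation}

\ref{rem:1} Let $\cJ$ be the cone \eqref{eq:J} for the family $\cQ$ and the numbers $\mu_Q:=\lambda(1-1/t_Q)$. Since $\ell(Q)\mu_Q^{1/p}\ge t_Q-1$, Proposition~\ref{prop:pack} gives
$$
i(\cJ)\ge c\sum_{Q\in\cQ}(t_Q-1)^N.
$$
Define $T(u_Q):=\sum_QT_Qu_Q\in W_0^{1,p}(\Omega)$. Assume that $(u_Q)\in\cJ$ and $u_Q|_R\in Y(R,\Lambda\lambda)$ for all $Q\in\cQ$ and $R\in\mathcal R_Q$. Summing the inequalities of Lemma~\ref{lem:exp}, we get $T(u_Q)\in M_0(\lambda;\Omega,1)$. In Lemma~\ref{lem:link}, each cube $R$ costs at most $n(\Lambda^{1/p})$. Thus, by \eqref{eq:whit},
$$
\cN(\lambda)\ge c\sum_{Q\in\cQ}(t_Q-1)^N-C\sum_{Q\in\cQ}t_Q^{N-1}\log t_Q\ge c|\Omega|t^N-Ct^{N-1}\log^2t.
$$

\ref{rem:2} Only the upper bound remains. Put $n_0(\tau):=\cN(\tau^p;K,1)\le n(\tau)$. For the cohomological index, the Dirichlet counting function of a domain is at least the sum of the counting functions of finitely many disjoint subdomains, see \cite{Maz} and \cite[Section~3]{BobPl}. This is the only place where we use this fact. Dividing $K$ into $l^N$ equal cubes, we get
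$$
l^Nn_0(\tau)\le n_0(l\tau)\le n(l\tau)\quad\text{for all } l\in\mathbb N.
$$
Letting $l\to+\infty$, we deduce from Lemma~\ref{lem:n} that $n_0(\tau)\le c\tau^N$.

Lemmas~\ref{lem:exp} and \ref{lem:link}, applied to the single cube $K$, give $n(\tau-1)\le n_0(\tau)+C\tau^{N-1}\log\tau$ for $\tau\ge2$. Replacing $\tau$ by $\tau+1$, we conclude that
\begin{equation}\label{eq:nup}
n(\tau)\le c\tau^N+C\tau^{N-1}\log\tau\quad\text{for all } \tau\ge2.
\end{equation}
If $u\in M_0(\lambda;\Omega,1)$, then $u|_Q\in M(Q,\lambda)$ for some cube $Q$ which either belongs to $\cQ$ or is one of the cubes of side $2^{-j_0}$ meeting $\partial\Omega$. Lemma~\ref{lem:cover}, \eqref{eq:nup} and \eqref{eq:whit} now yield
$$
\cN(\lambda)\le\sum_{Q\in\cQ}n(t_Q)+Ct^{N-1}n(4)\le c|\Omega|t^N+Ct^{N-1}\log^2t.
$$
This finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nodal}]
Let $\cN$ be the counting function for the cohomological index, and let $\lambda$ be the eigenvalue of $\varphi_k$. The cohomological index does not exceed the genus. So, in both cases of the proposition, $\lambda$ is at most the $k$-th cohomological index eigenvalue. Hence $\cN(\lambda)\le k-1$, and $\lambda\le Ck^{p/N}$ by Theorem~\ref{thm:weyl}.

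The restriction of $\varphi_k$ to any nodal domain, extended by zero, belongs to $W_0^{1,p}(\Omega)$, see \cite[Lemma~5.6]{CFG}. Testing \eqref{eq:D} with these restrictions, we see that $E(u)=\lambda\|u\|_p^p$ for every $u$ in their linear span. Consequently, $\nu(\varphi_k)\le\cN(\lambda+1)$.

Since $(\lambda+1)^{N/p}-\lambda^{N/p}=O(\lambda^{(N-1)/p})$, Theorem~\ref{thm:rem}~\ref{rem:2} implies, for all large $k$, that
$$
\nu(\varphi_k)-k\le\cN(\lambda+1)-\cN(\lambda)\le C\lambda^{(N-1)/p}\log^2\lambda\le Ck^{1-1/N}\log^2k.
$$
The finitely many remaining values of $k\ge2$ are covered by the bound $\nu(\varphi_k)\le\cN(\lambda+1)$ after enlarging $C$.
\end{proof}

\end{document}
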